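\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Supp}{\operatorname{Supp}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Torus orbits of low complexity]{Torus orbits of low complexity on Hilbert modular spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an irreducible arithmetic lattice in a product $G$ of $r\ge 3$ groups $\SL(2,K_i)$ over local fields of characteristic zero. We prove that an orbit of the diagonal group on $G/\Gamma$ is compact as soon as it can be covered by $O(R^r)$ Bowen balls of radius $R$. This confirms Margulis' orbit rigidity conjecture for a class of orbits of zero entropy which includes all linearly recurrent orbits and all orbits with an automatic coding. The proof applies the Subspace Theorem to a variety of representations, on which the $r$ factors give rise to $r$ disjoint divisors.

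We deduce a restriction on collections of binary quadratic forms whose values at integral points stay away from zero.
\end{abstract}

\maketitle

\section{Introduction}

Margulis conjectured that a split torus of dimension at least two, acting on a homogeneous space of finite volume, has homogeneous orbit closures unless the action has a factor of rank one \cite{Ma}. Excursions into the cusp produce exceptions \cite{Mau,Sh,To}. On Hilbert modular spaces, Tomanov \cite{To} studied the closures of the locally divergent orbits and found that rank two and higher rank behave quite differently. His methods do not concern bounded orbits. These are the orbits behind the problem of Cassels and Swinnerton-Dyer on products of linear forms \cite{CSD}, and they are the subject of this paper.

We first fix the setting. Let $K$ be a number field and $\B$ a quaternion algebra over $K$, possibly $M_2(K)$. Let $S$ be a set of $r$ places at which $\B$ splits, containing every archimedean place with this property. Denote the corresponding completions by $K_1,\dots,K_r$, and let $\OO$ be the ring of elements of $K$ integral at the finite places outside $S$. Let $\Gamma$ be a group of elements of $\B$ of reduced norm one, commensurable with the norm one group of an $\OO$-order. Then $\Gamma$ is an irreducible lattice in
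\[
G=\SL(2,K_1)\times\dots\times\SL(2,K_r).
\]
Write $\pi:G\to G/\Gamma$ for the projection and $D$ for the diagonal subgroup of $G$. The Hilbert modular spaces are obtained when $\B=M_2(K)$ and $S$ is the set of archimedean places. For real $K_i$, Margulis' conjecture contains the following statement.

\medskip
\textbf{Conjecture.} If $r\ge2$, every bounded $D$-orbit is compact or dense.
\medskip

The main evidence comes from entropy. By the measure classification theorems of Lindenstrauss \cite{Li} and Einsiedler--Lindenstrauss \cite{EL} (see \cite{EKL} for $\SL_n$), every element of $D$ has zero topological entropy on the closure of a counterexample. Those methods give no information on orbits of zero entropy. Moreover, analogous statements are false. Wang and Wei \cite{WW} have constructed bounded non-closed orbits of the maximal torus on $\mathrm{Sp}(2m,\R)/\mathrm{Sp}(2m,\Z)$. Over function fields, Huang and Shi \cite{HS} obtained such orbits from the substitution tiling of Adiceam, Nesharim and Lunnon \cite{ANL}.

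We prove the conjecture at the lower end of the complexity scale, for $r\geq 3$. Let $|\cdot|_i$ be the normalized absolute value of $K_i$. Fix $\theta_i\in K_i$ with $|\theta_i|_i=e^{b_i}>1$. For $t\in\Z^r$ put
\[
a(t)=\big(\operatorname{diag}(\theta_i^{t_i},\theta_i^{-t_i})\big)_{1\le i\le r}\in D,\qquad |t|=\max_i|t_i|.
\]
The group $a(\Z^r)$ is cocompact in $D$. For $R\ge0$ and $Q\ge2$ let
\[
U(R,Q)=\Big\{h\in G:\ h_i=\begin{pmatrix}\alpha&\beta\\ \beta'&\delta\end{pmatrix},\
\begin{array}{l}|\alpha|_i,|\delta|_i\le Q,\\ |\beta|_i,|\beta'|_i\le Qe^{-2b_iR}\end{array}\text{ for all } i\Big\}.
\]
The sets $U(R,Q)y$, $y\in G/\Gamma$, are the \emph{Bowen balls} of radius $R$. Two points of such a ball remain at bounded distance under all $a(t)$ with $|t|\le R$. The \emph{complexity} $N_x(R,Q)$ of the orbit $Dx$ is the least number of these balls needed to cover it.

\begin{thm}\label{main}
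Let $r\ge3$ and $x\in G/\Gamma$. If $N_x(R,Q)=O(R^r)$ as $R\to\infty$ for some $Q\ge 2$, then $Dx$ is compact.
\end{thm}

The lattice may be cocompact, and the fields $K_i$ may be real, complex or $p$-adic. No minimality is assumed. The rate $R^r$ is that of the self-similar aperiodic tilings of $\R^r$, and the theorem shows that no orbit has such a structure. Here are two ways of making this precise.

Call $Dx$ \emph{linearly recurrent} if there are $C$ and $Q$ such that, for all $R\ge1$ and $y\in Dx$, the orbit is contained in $U(R,Q)\{a(t)y:|t|\le CR\}$.

\begin{cor}\label{cor1}
If $r\ge3$, every linearly recurrent $D$-orbit is compact.
\end{cor}

A \emph{coding} of $D\pi(g)$ is a map $\phi:\Z^r\to\Gamma$ such that $\{a(t)g\phi(t):t\in\Z^r\}$ is bounded in $G$. Codings exist exactly when the orbit is bounded. If $e_1,\dots,e_r$ is the standard basis, then
\[
t\mapsto\big(\phi(t)^{-1}\phi(t+e_j)\big)_{1\le j\le r}
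\]
is an $r$-dimensional word on a finite alphabet. It plays the role of a continued fraction expansion. Let $p_\phi(R)$ be the number of its patterns on cubes of radius $R$. We call $\phi$ \emph{automatic} if this word is a letter-to-letter image of a word generated by a substitution which replaces each letter by a cube of fixed side at least $2$.

\begin{cor}\label{cor2}
Let $r\ge3$. Every coding $\phi$ of a bounded non-compact orbit satisfies $\limsup_{R\to\infty} p_\phi(R)/R^r=\infty$. In particular, $\phi$ is not automatic.
\end{cor}

Both corollaries fail for $r=1$, as the continued fractions with partial quotients given by the Fibonacci word or the Thue--Morse word show.

For the application, take $\Gamma=\SL(2,\OO)$. Let $f_i\in K_i[X,Y]$ be products of two independent linear forms with coefficients in $K_i$. Choose $g\in G$ such that $f_i$ is proportional to $XY\circ g_i$ for all $i$.

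\begin{thm}\label{forms}
Let $r\ge3$, and suppose that no form in $K[X,Y]$ is proportional to all the $f_i$. If
\[
\inf_{z\in\OO^2\setminus\{0\}}\ \prod_{i=1}^r|f_i(z)|_i>0,
\]
then $D\pi(g)$ has codings, and each of them satisfies $\limsup p_\phi(R)/R^r=\infty$.
\end{thm}

The closest earlier result known to us is due to Badziahin, Bugeaud, Einsiedler and Kleinbock \cite{BBEK}. They show that the partial quotients of a counterexample to the $p$-adic Littlewood conjecture have a complexity function $p(n)$ which is subexponential and satisfies $p(n)-n\to\infty$. That problem concerns a cone in the orbit of a point with a rational coordinate, whereas the orbits considered here have no distinguished rational data. The use of the Subspace Theorem to exclude minimal complexity is familiar from the work of Adamczewski and Bugeaud on digits of algebraic numbers \cite{AB}. In our situation no algebraic number is given in advance, and the main task is to construct a variety to which the Subspace Theorem applies.

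The paper is organized as follows. After the preliminaries of \S2, we show in \S3 that a non-compact orbit of low complexity cannot look periodic on large boxes. This is a quantitative form of the isolation argument of \cite{CSD,LW}. In \S4 we consider an orbit which is linearly recurrent on long ranges of scales. Its returns at one such scale are governed by a bounded number of elements of $\Gamma$. As the scale grows, these elements give a Zariski dense sequence of integral points on an affine variety. In \S5 we use actions on trees, in the manner of Morgan and Shalen \cite{MS}, to show that at the $r$ places these points approach $r$ \emph{disjoint} divisors at infinity. For a curve and $r\ge3$ this would contradict Siegel's theorem. In \S6 we reach a contradiction in any dimension by the method of Corvaja and Zannier \cite{CZ1,CZ2}, as developed in \cite{Le,Au,RV}. Theorem~\ref{main} and its corollaries are deduced in \S7, and Theorem~\ref{forms} in \S8.

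\section{Preliminaries}

\subsection{Notation}
The absolute values are normalized so that the product formula holds. Thus $|y+y'|_i\le2(|y|_i+|y'|_i)$. For a matrix $h$ we denote by $\|h\|_i$ the largest absolute value of an entry of $h_i$, and we put $\|h\|=\max_i\|h\|_i$. The \emph{coordinates} of an element of $\B$ are taken in a fixed $K$-basis, and $\tr$ is the reduced trace.

Replacing $\Gamma$ by $\pm\Gamma$ does not increase the complexity and does not affect compactness of orbits. So we assume that $-1\in\Gamma$. Note also that an orbit of finite complexity is bounded.

\subsection{Returns}
Let $x=\pi(g)$ and $g_p=a(p)g$. For $\gamma\in\Gamma$ and $p,q\in\Z^r$ we write
\[
\gamma:p\to q\ [R,Q]\qquad\text{if}\qquad g_q\gamma g_p^{-1}\in U(R,Q).
\]
The following rules are immediate and will be used freely.
\begin{enumerate}
\item[(i)] If $\gamma:p\to q\ [R,Q]$, then $\gamma^{-1}:q\to p\ [R,Q]$. Also $\gamma:p+v\to q+v\ [R-|v|,Q]$ for $|v|\le R$.
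\item[(ii)] If $\gamma:p\to q\ [R,Q]$ and $\gamma':q\to q'\ [R,Q']$, then $\gamma'\gamma:p\to q'\ [R,4QQ']$.
\item[(iii)] If $a(p)x$ and $a(q)x$ lie in one ball $U(R,Q)y$, then $\gamma:p\to q\ [R,4Q^2]$ for some $\gamma\in\Gamma$.
\end{enumerate}
We say that $Dx$ has \emph{no short periods} if for every $Q'$ there is $M$ such that
\[
\gamma:p\to q\ [M(|p-q|+1),Q']\quad\Longrightarrow\quad\gamma=\pm1 .
\]
This property does not depend on the choice of $g$ in $a(\Z^r)g\Gamma$.

\subsection{Liouville inequalities}
\begin{lem}\label{liou}
For every compact $\mathcal C\subset G$ there is $c_0$ with the following properties. Let $g'\in\mathcal C\Gamma$, $T\ge1$, and let $\gamma\in\Gamma$ satisfy $\|g'\gamma g'^{-1}\|\le e^T$.
\begin{enumerate}
\item[(a)] If $\gamma\ne1$, then $\|g'\gamma g'^{-1}-1\|_i\ge e^{-c_0T}$ for every $i$.
\item[(b)] If $\tr\gamma\ne\pm2$, then $|(\tr\gamma)^2-4|_i\ge e^{-c_0T}$ for every $i$.
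\item[(c)] The number of such $\gamma$ is bounded in terms of $T$ and $\mathcal C$.
\end{enumerate}
\end{lem}

\begin{proof}
After conjugating $\gamma$ in $\Gamma$ we may take $g'\in\mathcal C$. The coordinates of $\gamma$ are then at most $e^{O(T)}$ at the places of $S$. They have bounded denominators, since $\Gamma$ lies in a finitely generated $\OO$-module. They are bounded at the archimedean places outside $S$, since $\B$ ramifies there. Now apply the product formula to a non-zero coordinate of $\gamma-1$ and to $(\tr\gamma)^2-4$. Part (c) follows from the discreteness of $\Gamma$.
\end{proof}

\section{Orbits with short periods}

\begin{prop}\label{short}
Let $r\ge2$. Suppose that $Dx$ is not compact and that $N_x(R,Q)\le CR^r$ for all $R\ge1$. Then $Dx$ has no short periods.
\end{prop}

\begin{proof}
Suppose that, for some $Q'$ and arbitrarily large $M$, there is a non-central $\gamma:p\to q\ [Mm,Q']$, where $m=|p-q|+1$. Put $Q_1=4Q^2$.

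\emph{Step 1. A nearby torus.} The entries of $g_p\gamma g_p^{-1}$ are at most $e^{O(m)}$. Its off-diagonal entries $\beta,\beta'$ at the place $i$ are at most $e^{-2b_iMm+O(m)}$. Its diagonal entries satisfy $(\alpha-\delta)^2=(\tr\gamma)^2-4-4\beta\beta'$. If $\tr\gamma=\pm2$ and $M$ is large, then Lemma~\ref{liou}(a), applied to $\pm\gamma$, gives $\gamma=\pm1$. So $\tr\gamma\neq\pm 2$, and Lemma~\ref{liou}(b) gives $|\alpha-\delta|_i\ge e^{-O(m)}$. Solving for the eigenvectors by the contraction principle, we obtain
\[
g_p=ug_*,\qquad u\in U(Mm/2,2),\qquad g_*\gamma g_*^{-1}\in D.
\]
We have $u\notin D$. Otherwise $D$ would be the centralizer of an element of the stabilizer of $x$. Then $Dx$ would be closed \cite[Lemma 1.14]{Ra}, and hence compact.

For $\tau\in\Gamma$ put $\hat\tau=g_*\tau g_*^{-1}$, and let $\mathcal T=\{\tau\in\Gamma:\hat\tau\in D\}$. This group is the centralizer in $\Gamma$ of each of its non-central elements. For $\tau\in\mathcal T$ write $\hat\tau_j=\operatorname{diag}(\chi_j(\tau),\chi_j(\tau)^{-1})$, and call $\max_j\big|\log|\chi_j(\tau)|_j\big|/b_j$ the \emph{size} of $\tau$. Replace $\gamma$ by a non-central element of $\mathcal T$ of least size $s_0-1$. Then $s_0=O(m)$.

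Put $s=\max(s_0,s_*)$, where $s_*$ is a large integer to be chosen last. Then $u\in U(M's,2)$, and by increasing $M$ we can make $M'$ as large as we wish in terms of $s_*$. From now on, the constants $c_1,c_2,\dots$ and the implied constants are independent of $M$ and $s_*$.

By symmetry we may suppose that the upper right entry $\beta$ of some $u_i$ is non-zero. Fix this $i$ and write $b=b_i$ and $\chi=\chi_i$. Replace $p$, $g_*$ and $u$ by $p+ne_i$, $a(ne_i)g_*$ and $a(ne_i)ua(-ne_i)$, with $n\geq0$ chosen so that
\[
e^{-2b((c_1+2)s+1)}<|\beta|_i\le e^{-2b(c_1+2)s}.
\]
Here $c_1$ is a large constant. The other off-diagonal entries of $u$ do not increase. Let
\[
\Omega=\{v\in\Z^r:\ |v|\le M's/2,\ |v_i|\le s\}.
\]
For $v\in\Omega$ we have $u_v:=a(v)ua(-v)\in U(c_1s,2)$.

\emph{Step 2. Returns inside $\Omega$.} We claim that if $v,v'\in\Omega$, $\rho\ge(c_1+4)s$ and $\sigma:p+v\to p+v'\ [\rho,Q_1]$, then
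\begin{equation}\label{claim}
\sigma\in\mathcal T,\quad \|a(v'-v)\hat\sigma\|=O(1),\quad |\chi(\sigma)^2-1|_i=O\big(e^{-2b(\rho-(c_1+3)s)}\big).
\end{equation}
Put $h=g_{p+v'}\sigma g_{p+v}^{-1}$. Then $h'=a(v')\hat\sigma a(-v)=u_{v'}^{-1}hu_v$ lies in $U(c_1s,O(1))$. The conjugate of $\gamma\sigma\gamma^{-1}\sigma^{-1}$ by $a(v')g_*=u_{v'}^{-1}g_{p+v'}$ is $\hat\gamma h'\hat\gamma^{-1}h'^{-1}$. At each place $j$ it is within $O(e^{-2b_j(c_1-1)s})$ of $1$. For large $c_1$ it is therefore trivial, by Lemma~\ref{liou}(a). This gives the first two assertions.

Next, $h=a(v')u\hat\sigma u^{-1}a(-v)$. Its upper right entry at the place $i$ is
\[
\alpha\beta\,\big(\chi(\sigma)^{-1}-\chi(\sigma)\big)\,\theta_i^{v_i+v'_i},
\]
where $\alpha$, the upper left entry of $u_i$, is bounded away from $0$. This entry has absolute value at most $Q_1e^{-2b\rho}$, which gives the third assertion.

\emph{Step 3. An eigenvalue close to $\pm 1$.} At least $c_2^{r-1}s^r$ vectors $v\in\Omega$ satisfy $|v|\le c_2s$. The corresponding points $a(p+v)x$ are covered by $C(c_1+4)^rs^r$ balls of radius $(c_1+4)s$. Since $r\ge2$, we can choose $c_2$ so that one ball contains two of these points with $|v-v'|$ larger than any prescribed constant. By \eqref{claim} we obtain a non-central $\tau\in\mathcal T$ of size $O(s)$ with $|\chi(\tau)^2-1|_i=O(e^{-2bs})$. By Lemma~\ref{liou}(b), $|\chi(\tau)^2-1|_i\ge e^{-c_3s}$.

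Put $J=s_*^{r+1}$. For large $s_*$ the binomial formula shows that $|\chi(\tau)^l|_i$ lies between $1/2$ and $2$, and that
\begin{equation}\label{sep}
|\chi(\tau)^{2l}-1|_i\ge e^{-(c_3+1)s}\qquad(1\le |l|\le J).
\end{equation}

\emph{Step 4. Counting.} For $0\le j\le J$ choose $t^{(j)}\in\Z^r$, with $i$-th coordinate $0$, such that $\|a(t^{(j)})\hat\tau^j\|=O(1)$. Consider the pairs $(j,v)$ with $|v|\le s_0/4$. There are at least $J(s_0/4)^r$ of them, and $t^{(j)}+v\in\Omega$ when $M'$ is large. We show that, for a large constant $c_4$, a ball of radius $c_4s$ contains $a(p+t^{(j)}+v)x$ for only $O(1)$ pairs.

Fix one such pair $(j_0,v^0)$. For any other pair $(j,v)$, let $\sigma$ be the element given by rule (iii), and put $\kappa=\sigma\tau^{j_0-j}$. By \eqref{claim}, $\kappa\in\mathcal T$ and $\|a(v-v^0)\hat\kappa\|=O(1)$. Thus $\kappa$ has size at most $s_0/2+O(1)$. If $s_0$ is large this forces $\kappa=\pm1$. If not, Lemma~\ref{liou}(c) leaves $O(1)$ possibilities for $\kappa$. Each $\kappa$ determines $v$ up to $O(1)$ choices. It determines $j$ as well, by the last assertion of \eqref{claim} together with \eqref{sep}, once $c_4$ is large.

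Hence $Js_0^r=O(N_x(c_4s,Q))=O(s_*^rs_0^r)$. This is false for large $s_*$.
\end{proof}

\section{Limits of recurrent orbits}

The next proposition is the core of the paper. It says that linear recurrence breaks down near every point of the orbit, in every sufficiently long range of scales.

\begin{prop}\label{core}
Let $r\ge3$, and let $Dx$ be a bounded orbit with no short periods. For all integers $C\ge1$ and $Q\ge2$ there is an integer $M$ with the following property. For every integer $R\ge M$ and every $p_0\in\Z^r$ there exist an integer $\rho\in[R,MR]$ and points $p,q$ within distance $MR$ of $p_0$ such that
\[
\gamma:p\to q'\ [\rho,Q],\qquad|q'-q|\le C\rho
\]
has no solution $(\gamma,q')$.
\end{prop}

The proof occupies \S\S4--6. Suppose the proposition fails for $C$ and $Q$. For each $k$ we then have an integer $R_k\ge k$ and, after moving $p_0$ to $0$, an element $g=g^{(k)}$ in a fixed compact subset of $G$, with $\pi(g)\in Dx$, such that the following holds.
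\begin{quote}
$(\ast)$ For every integer $\rho\in[R_k,kR_k]$ and all $p,q$ with $|p|,|q|\le kR_k$ there are $\gamma$ and $q'$ with $\gamma:p\to q'\ [\rho,Q]$ and $|q'-q|\le C\rho$.
\end{quote}
We write $R=R_k$ and often omit the index $k$. It is always assumed large, and implied constants do not depend on it.

\subsection{A bounded set of generators}
Put $C_1=(C+1)(2C+5)$ and
\[
\Sigma_k(\rho,Q')=\{\gamma\in\Gamma:\ \gamma:0\to t\ [\rho,Q']\text{ for some }|t|\le C_1\rho\}.
\]

\begin{lem}\label{step}
Let $\rho\in[R,\sqrt k\,R]$ be an integer. Suppose that $\gamma:0\to t\ [\rho,Q']$ and $\gamma':0\to t'\ [\rho,Q']$, with $|t|\le kR$ and $|t-t'|\le(2C+4)\rho$. Then
\[
\gamma^{-1}\gamma'\in\Sigma_k(\rho,4QQ')^{-1}\Sigma_k(\rho,4QQ').
\]
\end{lem}

\begin{proof}
By $(\ast)$ there is $\sigma:t\to u\ [(2C+5)\rho,Q]$ with $|u|\le C(2C+5)\rho$. Then $\sigma:t'\to u+t'-t\ [\rho,Q]$. So both $\sigma\gamma$ and $\sigma\gamma'$ belong to $\Sigma_k(\rho,4QQ')$.
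\end{proof}

Let $\Sigma_k=\Sigma_k(R,64Q^4)$. \emph{The cardinality of $\Sigma_k$ is bounded.} Indeed, if $\gamma,\gamma'\in\Sigma_k$ correspond to $t,t'$, then $\gamma'\gamma^{-1}:t\to t'\ [R,O(1)]$. As there are no short periods, $\gamma'=\pm\gamma$ whenever $|t-t'|$ is less than a fixed small multiple of $R$. We list the elements of $\Sigma_k$, with repetitions, as a tuple whose length is independent of $k$.

For $v\in\Z^r$ with $|v|\le k$, use $(\ast)$ to choose
\[
\gamma_v:0\to t(v)\ [R,Q],\qquad |t(v)-Rv|\le CR,
\]
with $\gamma_0=1$ and $t(0)=0$. By Lemma~\ref{step}, $\gamma_v^{-1}\gamma_{v'}\in\Sigma_k^{-1}\Sigma_k$ if $|v-v'|=1$ and $|v|\le k/2$.

\subsection{The limit}
Fix a non-principal ultrafilter $\omega$ on the set of indices $k$. Let ${}^*K$ be the corresponding ultrapower of $K$, and denote the class of a sequence by square brackets. The tuples $\Sigma_k$ define a finite set $\Sigma$ of norm one elements of $\B\otimes{}^*K$. Let $\Lambda$ be the group generated by $\Sigma$. Let $\cA\subset{}^*K$ be the $K$-algebra generated by the coordinates of the elements of $\Sigma$, and let $\F$ be its field of fractions. Then $\cA$ is a finitely generated domain, and $K$ is algebraically closed in $\F$. The coordinates of all elements of $\Lambda$ lie in $\cA$.

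By a \emph{valuation} we mean a real-valued valuation of $\F$ which is trivial on $K$. Let $f=[f_k]\in\cA$ be non-zero. Then $|f_k|_i\le e^{O(R_k)}$ for all $i$, the $f_k$ have bounded denominators, and they are bounded at the archimedean places outside $S$. By the product formula,
\[
w_i(f)=-\lim_\omega\frac{\log|f_k|_i}{R_k}
\]
is finite. This defines valuations $w_1,\dots,w_r$.

For a valuation $w$ and $\gamma\in\Lambda$, let $\ell_w(\gamma)$ be the maximum of $-w(f)$ over the coordinates $f$ of $\gamma$. Put
\[
d_w(\gamma,\gamma')=\ell_w(\gamma^{-1}\gamma'),\qquad H(w)=\max_{\sigma\in\Sigma}\ell_w(\sigma).
\]
Extend the constants to a splitting field of $\B$. Then $\ell_w$ can equally be computed from matrix entries, and $\Lambda$ acts on the tree of $\SL_2$ over the resulting valued field \cite{MS}. Hence $d_w$ is the pseudo-metric induced on an orbit in an $\R$-tree. We identify $\gamma$ with the corresponding point of this orbit, and write $o$ for the point corresponding to $1$.

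For a sequence $P=(P_k)$ in $\Z^r$ with $|P_k|=o(k)$ define
\[
F_P:\Z^r\to\Lambda,\qquad F_P(v)=[\gamma_{P_k}^{-1}\gamma_{P_k+v}].
\]
The values lie in $\Lambda$ because $\gamma_{P_k}^{-1}\gamma_{P_k+v}$ is a word of length at most $2|v|$ in $\Sigma_k^{\pm1}$, and one such word occurs for $\omega$-almost all $k$. For the same reason
\begin{equation}\label{lip}
d_w(F_P(v),F_P(v'))\le2H(w)|v-v'|.
\end{equation}
We write $F$ for $F_0$. Since $g\gamma_vg^{-1}\in a(-t(v))U(R,Q)$, we have
\begin{equation}\label{atwi}
\ell_{w_i}(F(v))=b_i|v_i|+O(1).
\end{equation}

\begin{lem}\label{rep}
There is $C_2$ with the following property. Given $P,P'$, points $p,q\in\Z^r$ and an integer $n\ge1$, there is $u$ with $|u-q|\le C_2n$ such that, for all $w$ and all $|v|,|v'|\le n$,
\[
\big|d_w(F_{P'}(u+v),F_{P'}(u+v'))-d_w(F_P(p+v),F_P(p+v'))\big|\le4H(w).
\]
\end{lem}

\begin{proof}
By $(\ast)$ there is $\sigma:R(P+p)\to q'\ [(n+C+1)R,Q]$ with $|q'-R(P'+q)|\le C(n+C+1)R$. Choose $u$ with $|q'-R(P'+u)|\le R$. Then $|u-q|\le C_2n$ for $C_2=C(C+2)+1$, and $u$ is the same for $\omega$-almost all $k$.

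For $|v|\le n$ we have $\sigma\gamma_{P+p+v}:0\to t\ [R,4Q^2]$, where $t$ is within $(2C+1)R$ of $t(P'+u+v)$. Put $\sigma'=[\gamma_{P'}^{-1}\sigma\gamma_P]$. Lemma~\ref{step} gives
\[
F_{P'}(u+v)^{-1}\sigma'F_P(p+v)\in\Sigma^{-1}\Sigma.
\]
The case $v=0$ shows that $\sigma'\in\Lambda$. The assertion follows because $d_w$ is left invariant.
\end{proof}

\subsection{Branching}
For each place we now find two limits which stay together along a hyperplane and move apart across it. This is an analogue of the asymptotic pairs of Boyle and Lind \cite{BL}.

\begin{lem}\label{branch}
For each $i$ there are maps $F_i^\flat=F_P$ and $F_i^\sharp$, the latter a left translate of some $F_{P'}$ by an element of $\Lambda$, such that:
\begin{enumerate}
\item[(a)] $F_i^\flat(v)^{-1}F_i^\sharp(v)\in\Sigma^{-1}\Sigma$ whenever $v_i=0$;
\item[(b)] for one choice of sign, $d_{w_i}(F_i^\flat(\pm me_i),F_i^\sharp(\pm me_i))\ge2b_im-O(1)$ for all $m\ge1$.
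\end{enumerate}
\end{lem}

\begin{proof}
Put $\rho=\lfloor\sqrt k\rfloor R$ and $\Sigma'=\Sigma_k(\rho,4Q^2)$. We first show that $\Sigma'$ is not commutative. Suppose it is. By $(\ast)$ it contains some $\tau:0\to t\ [\rho,Q]$ with $\rho\le|t|\le C_1\rho$, and $\tau$ is non-central. Fix a large $M$, and use $(\ast)$ to choose $\tau_\pm:0\to t_\pm\ [\rho,Q]$ with $t_\pm$ within $C\rho$ of $\pm M\rho(1,\dots,1)$. Join $0$ to $t_\pm$ by a chain of such returns. Lemma~\ref{step} then shows that $\tau_\pm$ lie in the group generated by $\Sigma'$, so they commute with $\tau$. With $h_\pm=g_{t_\pm}\tau_\pm g^{-1}\in U(\rho,Q)$ this reads
\[
a(t_\pm)\,(g\tau g^{-1})\,a(-t_\pm)=h_\pm(g\tau g^{-1})h_\pm^{-1}.
\]
The right side has norm $e^{O(\rho)}$, uniformly in $M$. Comparing off-diagonal entries gives $\tau:0\to t\ [(M-O(1))\rho,Q]$. For large $M$ this is a short period, a contradiction.

Take two non-commuting elements of $\Sigma'$, and apply Lemma~\ref{liou}(a) to their commutator. It follows that for one of them, say $\tau:0\to t\ [\rho,4Q^2]$, the matrix $g_t\tau g^{-1}$ has an off-diagonal entry $\beta$ at the place $i$ with $|\beta|_i\ge e^{-O(\rho)}$. We treat the case in which $\beta$ is the upper right entry for $\omega$-almost all $k$. The other case is symmetric and gives the other sign in (b).

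Choose $n$ so that $\beta_1=\theta_i^{2n}\beta$ satisfies
\[
e^{-2b_i((C+2)R+1)}<|\beta_1|_i\le e^{-2b_i(C+2)R}.
\]
Then $0\le n=O(\rho)$. Put $p=ne_i$ and $p'=p+t$. The matrix $h=g_{p'}\tau g_p^{-1}$ has upper right entry $\beta_1$ at the place $i$. Its other off-diagonal entries satisfy the bounds defining $U(\rho,4Q^2)$. Therefore
\[
\tau:p+z\to p'+z\ [R,4Q^2]\qquad\text{if }|z_i|\le(C+1)R,\ |z|\le\rho-R.
\]
Choose $P,P'$ with $|RP-p|\le R$ and $|RP'-p'|\le R$. These have norm $O(\sqrt k)$.

Fix $v$ with $v_i=0$ and apply the last formula to $z=t(P+v)-p$. We get $\tau\gamma_{P+v}:0\to p'+z\ [R,16Q^3]$, and $p'+z$ is within $(2C+2)R$ of $t(P'+v)$. By Lemma~\ref{step},
\[
(\tau\gamma_{P+v})^{-1}\gamma_{P'+v}\in\Sigma_k^{-1}\Sigma_k .
\]
So (a) holds for $F_i^\flat=F_P$ and $F_i^\sharp(v)=[\gamma_P^{-1}\tau^{-1}\gamma_{P'+v}]$. The case $v=0$ shows that $F_i^\sharp=F_i^\sharp(0)F_{P'}$ with $F_i^\sharp(0)\in\Lambda$.

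Finally let $v=me_i$. Up to factors in $U(R,Q)$ on either side, the matrix $g\gamma_{P'+v}^{-1}\tau\gamma_{P+v}g^{-1}$ equals
\[
a\big(t(P'+v)-p'\big)\,h\,a\big(p-t(P+v)\big).
\]
The upper right entry of this matrix at the place $i$ has absolute value $e^{2b_imR+O(R)}$. This proves (b).
\end{proof}

\section{Trees and divisors at infinity}

We use the following elementary fact about $\R$-trees.
\begin{quote}
(T) Let $(y_n)$ be a sequence with $d(y_n,y_{n+1})>2\kappa$, such that each $y_n$ is within $\kappa$ of the segment $[y_{n-1},y_{n+1}]$. Then each $y_n$ is within $\kappa$ of $[y_l,y_m]$ for $l\le n\le m$, and $d(y_l,y_m)\ge\sum_{l\le n<m}(d(y_n,y_{n+1})-2\kappa)$.
\end{quote}
Recall that the distance from $y$ to $[y',y'']$ is $\frac12(d(y,y')+d(y,y'')-d(y',y''))$.

\subsection{Linearization}
\begin{lem}\label{lin}
For every valuation $w$ there is a linear form $\lambda_w$ on $\R^r$ with the following property. For each $\varepsilon>0$ there is $N(\varepsilon)$, independent of $w$ and $P$, such that
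\[
\big|d_w(F_P(v),F_P(v'))-|\lambda_w(v-v')|\big|\le\varepsilon H(w)|v-v'|\quad\text{if }|v-v'|\ge N(\varepsilon).
\]
\end{lem}

\begin{proof}
If $H(w)=0$, take $\lambda_w=0$. Otherwise rescale $w$ so that $H(w)=1$. Let $0<\eta<1/2$. We claim that there is $N_1$ such that every such $w$ admits an integer $n\in[1/\eta,N_1]$ and a linear form $\lambda$ with
\begin{equation}\label{local}
\big|d_w(F_P(v),F_P(v'))-|\lambda(v-v')|\big|\le\eta n\qquad(\text{all }P,\ |v-v'|\le n).
\end{equation}
Suppose not, and let $w^{(j)}$ be a counterexample for $N_1=j$. By \eqref{lip}, a subsequence of the pseudo-metrics
\[
(y,y')\mapsto j^{-1}d_{w^{(j)}}\big(F(\lfloor jy\rfloor),F(\lfloor jy'\rfloor)\big)
\]
on $\R^r$ converges locally uniformly to a Lipschitz pseudo-metric $d_\infty$. The limit satisfies the four-point condition of trees. Kirchheim's differentiation theorem \cite[Theorem 2]{Ki} states that for almost every $y_0$ there is a seminorm $\|\cdot\|_0$ with
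\[
d_\infty(y,y')=\|y-y'\|_0+o(|y-y_0|+|y'-y_0|).
\]
This seminorm also satisfies the four-point condition. Since a normed plane does not, $\|\cdot\|_0=|\lambda|$ for a linear form $\lambda$.

Thus, given $\eta'>0$, there is $\delta\in(0,1)$ such that for large $j$ in the subsequence $d_{w^{(j)}}(F(v),F(v'))$ differs from $|\lambda(v-v')|$ by at most $\eta'\delta j$ on the cube of radius $\delta j$ about $\lfloor jy_0\rfloor$. Put $n=\lfloor\delta j/(C_2+2)\rfloor$. By Lemma~\ref{rep}, every cube of radius $n$ for every $F_P$ is matched inside this cube, with error at most $4$. For small $\eta'$ and large $j$ we obtain \eqref{local}, a contradiction.

Now let $u=v'-v$ satisfy $|u|\ge N_1$. Put $l=\lceil4|u|/n\rceil$, and let $y_m$ be the value of $F_P$ at a lattice point nearest to $v+mu/l$, for $0\le m\le l$. By \eqref{lip} and \eqref{local}, $\lambda$ has norm $O(1)$, and
\begin{align*}
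d_w(y_m,y_{m+1})&=|\lambda(u)|/l+O(\eta n),\\
d_w(y_{m-1},y_{m+1})&=2|\lambda(u)|/l+O(\eta n).
\end{align*}
As $ln=O(|u|)$, the triangle inequality gives $d_w(y_0,y_l)\le|\lambda(u)|+O(\eta|u|)$. If $|\lambda(u)|/l$ exceeds a suitable multiple of $\eta n$, then (T) applies with $\kappa=O(\eta n)$ and gives $d_w(y_0,y_l)\ge|\lambda(u)|-O(\eta|u|)$. Otherwise $|\lambda(u)|=O(\eta|u|)$, and this lower bound is trivial.

The form $\lambda$ depends on $\eta$. But the estimate just proved shows that, as $\eta\to0$, the seminorms $|\lambda|$ converge, with error $O(\eta)$, to a seminorm $|\lambda_w|$.
\end{proof}

\subsection{Types}
Put
\[
\Delta_i(w)=\limsup_{|n|\to\infty}\frac{d_w(F_i^\flat(ne_i),F_i^\sharp(ne_i))}{|n|}.
\]
We say that $w$ is \emph{of type $i$} if $\Delta_i(w)>0$. By Lemma~\ref{branch}(b), $w_i$ is of type $i$.

\begin{lem}\label{type}
Let $w$ be of type $i$.
\begin{enumerate}
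\item[(a)] We have $\Delta_i(w)=2|\lambda_w(e_i)|$.
\item[(b)] We have $\lambda_w(e_j)=0$ for $j\ne i$. In particular $w$ has no other type.
\item[(c)] There are a finite set $\mathcal E\subset\Lambda$ and $\eta>0$ such that every valuation $w'$ with $|\ell_{w'}-\ell_w|<\eta$ on $\mathcal E$ is of type $i$.
\end{enumerate}
\end{lem}

\begin{proof}
Lemma~\ref{lin} applies to both $F_i^\flat$ and $F_i^\sharp$, and $d_w(o,F_i^\sharp(0))\le2H(w)$. Hence $0<\Delta_i(w)\le2|\lambda_w(e_i)|$. Choose $\varepsilon$ with $12\varepsilon H(w)<|\lambda_w(e_i)|$ and an integer $N\ge N(\varepsilon)$. Put $y_n=F_i^\flat(nNe_i)$ and $z_n=F_i^\sharp(nNe_i)$.

Consider any valuation $w'$ with
\begin{equation}\label{open1}
\ell_{w'}(F(Ne_i))>11\varepsilon NH(w').
\end{equation}
The valuation $w$ is one. By Lemma~\ref{lin}, $|\lambda_{w'}(e_i)|>10\varepsilon H(w')$, and both sequences satisfy (T) for $d=d_{w'}$ with $\kappa=2\varepsilon NH(w')$. So, as $n\to+\infty$, each of them converges to an end of the tree. Each stays within $\kappa+2H(w')$ of the ray from $o$ to that end. If the two ends coincide, then for all $n\ge 0$
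\begin{equation}\label{open2}
d(y_n,z_n)\le|d(o,y_n)-d(o,z_n)|+4\kappa+8H(w'),
\end{equation}
and the right side is $o(n)$. If the ends differ, then
\[
d(y_n,z_n)=d(o,y_n)+d(o,z_n)-O(1)=2nN|\lambda_{w'}(e_i)|+o(n),
\]
and \eqref{open2} fails for large $n$. The same holds as $n\to-\infty$. This proves (a). It also shows that a valuation satisfying \eqref{open1} is of type $i$ if and only if \eqref{open2} fails for some $n\in\Z$. Both conditions are strict inequalities involving $\ell_{w'}$ at finitely many elements, which proves (c).

For (b), suppose $\lambda_w(e_j)\ne0$ with $j\ne i$. Choose an integer $m$ with $m|\lambda_w(e_j)|\ge|\lambda_w(e_i)|$. By Lemma~\ref{lin}, $F_i^\flat(ne_i)$ is within $o(|n|)$ of the segment joining $F_i^\flat(mne_j)$ to $F_i^\flat(-mne_j)$. Its distance from the first endpoint is $|\lambda_w(ne_i-mne_j)|+o(|n|)$. The same is true for $F_i^\sharp$. By Lemma~\ref{branch}(a), corresponding endpoints of the two segments are within $2H(w)$ of each other. Hence $\Delta_i(w)=0$, a contradiction.
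\end{proof}

\begin{lem}\label{segment}
Let $w^s$, $0\le s\le1$, be valuations such that $s\mapsto\ell_{w^s}(\gamma)$ is convex and continuous for every $\gamma\in\Lambda$. Suppose that $\max_j|\lambda_{w^s}(e_j)|\ge c>0$ for all $s$. If one $w^s$ is of type $i$, then all are.
\end{lem}

\begin{proof}
The function $s\mapsto\Delta_i(w^s)$ is finite, and it is convex as an upper limit of convex functions. By Lemma~\ref{type}(a),(b) it takes no value in $(0,2c)$. By Lemma~\ref{type}(c) it is positive at some interior point. A convex function is continuous on $(0,1)$, so this one is at least $2c$ there. By convexity its values at $0$ and $1$ are at least its one-sided limits.
\end{proof}

\subsection{Disjoint divisors}
Let $Y$ be a smooth projective variety over $K$ with function field $\F$, and let $\mathbf D$ be a divisor on $Y$. We write $w(\mathbf D)$ for the value of $w$ on a local equation of $\mathbf D$ at the center of $w$.

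\begin{prop}\label{divisors}
For every $c>0$ there are such a variety $Y$ and effective divisors $\bA,\bE_1,\dots,\bE_r$ on it with the following properties.
\begin{enumerate}
\item[(a)] The divisor $\bA$ is nef and big. Every function which is regular outside $\Supp\bA$ is integral over $\cA$.
\item[(b)] The supports of the $\bE_i$ are pairwise disjoint and lie in $\Supp\bA$. Each $\bA+\bE_i$ is nef.
\item[(c)] We have $\min_iw_i(\bE_i)>c\max_iw_i(\bA)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\varepsilon>0$ be small and let $m\ge\max(N(\varepsilon),1/\varepsilon)$ be an integer. Put $\vartheta=\lceil\varepsilon m\rceil$ and $\psi(w)=\max_j\ell_w(F(me_j))$. By Lemma~\ref{lin},
\begin{equation}\label{drift}
m\max_j|\lambda_w(e_j)|\ge\psi(w)-\vartheta H(w).
\end{equation}
By \eqref{atwi}, $\psi(w_i)\ge b_im-O(1)$, whereas $\vartheta H(w_i)=O(\varepsilon m)$.

The coordinates of the elements of $\Sigma$ embed $X=\operatorname{Spec}\cA$ in an affine space. Let $\overline X$ be its projective closure. It has positive dimension, since $w_1$ is non-trivial. Let $W\subset\cA$ be spanned by the monomials of degree at most $\vartheta$ in these coordinates, together with the coordinates of the $F(me_j)$. Let $\mathcal F\subset\cA$ be the set of non-zero coordinates of the elements of the sets $\mathcal E$ that Lemma~\ref{type}(c) attaches to $w_1,\dots,w_r$.

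By resolution of singularities there is a birational morphism $Y\to\overline X$, with $Y$ smooth and projective, such that:
\begin{itemize}
\item the rational map defined by $W$ is a morphism on $Y$;
\item the pull-back $\bH$ of the hyperplane at infinity and the divisors of all $f\in\mathcal F$ are supported on one simple normal crossings divisor $\mathbf Z$.
\end{itemize}
Put $\bA=\vartheta\bH$. Then (a) holds, because $Y\setminus\Supp\bH$ is proper over $X$. The polar divisor of $W$ is base point free and has the form $\bA+\bE$, with $\bE$ effective and supported in $\Supp\bA$. For every valuation $w$,
\[
w(\bA)=\vartheta H(w),\qquad w(\bE)=\max\big(\psi(w)-\vartheta H(w),0\big).
\]
For small $\varepsilon$ we thus have $\min_i w_i(\bE)>c\max_i w_i(\bA)$. In particular the center $y_i$ of $w_i$ lies in $\Supp\bE$. Let $\bE_i$ be the part of $\bE$ supported on the connected component containing $y_i$. Then (c) holds. A curve in $\Supp\bE_i$ has the same intersection number with $\bE_i$ as with $\bE$, and any other curve has non-negative intersection with $\bE_i$. So $\bA+\bE_i$ is nef.

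It remains to prove that these $r$ connected components are distinct. We show that $\operatorname{ord}_Z$ is of type $i$ for every irreducible component $Z$ of $\bE_i$. By Lemma~\ref{type}(b) this suffices.

Let $z_1,\dots,z_l$ be local equations of the components of $\mathbf Z$ through a point $y\in Y$. For $\alpha\in\R_{\ge0}^l$ let $w_\alpha$ be the monomial valuation with $w_\alpha(z_j)=\alpha_j$, taken at the generic point of the stratum containing $y$ \cite[\S3.1]{JM}. Every $f\in\cA\setminus\{0\}$ has its poles in $\mathbf Z$. So $w_\alpha(f)$ is the minimum of finitely many linear functions of $\alpha$. Consequently $\ell_{w_\alpha}(\gamma)$ is convex and continuous in $\alpha$, while $w_\alpha(\bE)$ is linear. By \eqref{drift} and Lemma~\ref{segment}:
\begin{quote}
if $w_\alpha(\bE)>0$, $w_{\alpha'}(\bE)>0$ and $w_\alpha$ is of type $i$, then so is $w_{\alpha'}$.
\end{quote}
First take $y=y_i$ and $\alpha_j=w_i(z_j)$. Near $y_i$, each $f\in\mathcal F$ is a unit times a monomial in the $z_j$. So $w_\alpha$ agrees with $w_i$ on $\mathcal F$ and on $\bE$, and it is of type $i$ by Lemma~\ref{type}(c). Hence $\operatorname{ord}_Z$ is of type $i$ for every component $Z$ of $\bE$ through $y_i$. Next take for $y$ a common point of two components $Z,Z'$ of $\bE$. We see that $\operatorname{ord}_Z$ is of type $i$ if and only if $\operatorname{ord}_{Z'}$ is. Since $\Supp\bE_i$ is connected, the proof is complete.
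\end{proof}

\section{Proof of Proposition \ref{core}}

We use the Subspace Theorem in the following form \cite[\S7.2]{BG}. Let $S'$ be a finite set of places of $K$ containing the archimedean ones, and let $\delta>0$. For each $\mathfrak v\in S'$ let $L_{\mathfrak v,1},\dots,L_{\mathfrak v,N}$ be independent linear forms over $K$ in $N$ variables. Then the non-zero $S'$-integral vectors $y$ with
\[
\prod_{\mathfrak v\in S'}\prod_{j=1}^N|L_{\mathfrak v,j}(y)|_{\mathfrak v}\le\operatorname{Ht}(y)^{-\delta}
\]
lie in finitely many proper subspaces of $K^N$. Here $\operatorname{Ht}$ is the projective height.

\begin{lem}\label{subspace}
Let $V\subset\F$ be a finite-dimensional $K$-space of elements integral over $\cA$. For any bases $\mathcal B_1,\dots,\mathcal B_r$ of $V$,
\[
\sum_{i=1}^r\sum_{f\in\mathcal B_i}w_i(f)\le0.
\]
\end{lem}

\begin{proof}
Represent a fixed basis of $V$ by a sequence of vectors $y_k\in K^N$. By integrality we may scale the basis so that, for $\omega$-almost all $k$, the vector $y_k$ lies in $\OO^N$, is bounded at the archimedean places outside $S$, and has height $e^{O(R_k)}$. Let $S'$ consist of $S$ and the archimedean places. At the $i$-th place of $S$ use the linear forms which express $\mathcal B_i$ in the fixed basis. At the other places use the coordinates.

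If the double sum were positive, then $\omega$-almost all $y_k$ would satisfy the inequality of the Subspace Theorem for some $\delta>0$. They would then lie in a single proper subspace. This would be a linear relation in ${}^*K$ among the elements of a basis.
\end{proof}

Let $n$ be the transcendence degree of $\F$ over $K$. We now prove that there is $\nu=\nu(n,r)$ such that any divisors with properties (a) and (b) of Proposition~\ref{divisors}, and with all $w_i(\bE_i)>0$, satisfy
\begin{equation}\label{goal}
\mu:=\min_iw_i(\bE_i)\le4\nu\max_iw_i(\bA).
\end{equation}
Since $n$ does not depend on $c$, this contradicts Proposition~\ref{divisors} for $c=4\nu$ and proves Proposition~\ref{core}.

Choose rational numbers $c_i\in(0,1]$ with $0.99\mu\le c_iw_i(\bE_i)\le\mu$. For a large integer $\nu\ge2n$ put
\[
\bL=\nu\bA+\sum_jc_j\bE_j,\qquad\bL_i=\bL-c_i\bE_i.
\]
These $\Q$-divisors are nef, by (b). Since the $\bE_j$ are disjoint,
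\[
\bL^n=\nu^n\bA^n+\sum_ju_j,\qquad\bL_i^n=\bL^n-u_i,
\]
where $u_j=(\nu\bA+c_j\bE_j)^n-\nu^n\bA^n$. For $0\le s\le1$ we can write $\nu\bA+s\bE_j$ as the sum $(\nu-s)\bA+s(\bA+\bE_j)$ of nef divisors. Hence
\begin{equation}\label{uj}
u_j=\int_0^{c_j}n\,(\nu\bA+s\bE_j)^{n-1}\!\cdot\bE_j\,ds\ \ge\ nc_j(\nu-1)^{n-1}\bA^{n-1}\!\cdot\bE_j\ \ge\ 0.
\end{equation}
In particular $\sum_ju_j\le\bL^n$ and $\sum_i\bL_i^n\ge(r-1)\bL^n$.

We estimate $\vol(\bL-s\bE_i)$ from below. For $0\le s\le c_i$ it is at least $\bL_i^n$. Now let $s=c_i+y$ with $0\le y\le2c_i$. Then
\[
\bL-s\bE_i=\mathbf M-y(\bA+\bE_i),\qquad\mathbf M=\bL_i+y\bA.
\]
For nef divisors $\mathbf M$ and $\mathbf M'$ one has $\vol(\mathbf M-\mathbf M')\ge\mathbf M^n-n\mathbf M^{n-1}\cdot\mathbf M'$ \cite[\S2.2]{La}. In our case $\mathbf M^n\ge\bL_i^n$ and $\mathbf M^{n-1}\cdot\bA\le\mathbf M^n/\nu$. By disjointness,
\[
\mathbf M^{n-1}\cdot\bE_i=(\nu+y)^{n-1}\bA^{n-1}\cdot\bE_i.
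\]
Put $\kappa=((\nu+2)/(\nu-1))^{n-1}$. Using \eqref{uj} we get
\[
\vol(\bL-s\bE_i)\ge(1-2n/\nu)\,\bL_i^n-\kappa\,u_i\,y/c_i.
\]
Integrating over $0\le s\le3c_i$ and summing over $i$, we find
\begin{align*}
\sum_i\frac1{c_i}\int_0^\infty\vol(\bL-s\bE_i)\,ds&\ge\sum_i\big((3-4n/\nu)\bL_i^n-2\kappa u_i\big)\\
&\ge\big((3-4n/\nu)(r-1)-2\kappa\big)\bL^n.
\end{align*}
As $\nu\to\infty$, the last coefficient tends to $3r-5$. \emph{Since $r\ge3$, this limit is at least $4r/3$.} We fix $\nu=\nu(n,r)$ so that the coefficient is at least $1.3\,r$.

For sufficiently divisible $m$, view $V=H^0(Y,m\bL)$ as a subspace of $\F$. By (a) its elements are integral over $\cA$. Let $\mathcal B_i$ be a basis adapted to the filtration by the spaces $H^0(Y,m\bL-j\bE_i)$, $j\ge0$. An element $f$ of the $j$-th space satisfies $w_i(f)\ge-mw_i(\bL)+jw_i(\bE_i)$. Therefore
\[
\sum_{f\in\mathcal B_i}w_i(f)\ge-m\,w_i(\bL)\,h^0(m\bL)+w_i(\bE_i)\sum_{j\ge1}h^0(m\bL-j\bE_i).
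\]
Apply Lemma~\ref{subspace}, divide by $m^{n+1}/n!$, and let $m\to\infty$. The terms of the last sum decrease with $j$, so comparison with Riemann sums gives
\[
\bL^n\sum_iw_i(\bL)\ \ge\ \sum_iw_i(\bE_i)\int_0^\infty\vol(\bL-s\bE_i)\,ds\ \ge\ 0.99\cdot1.3\,r\mu\,\bL^n.
\]
The center of $w_i$ lies on $\bE_i$, so $w_i(\bE_j)=0$ for $j\ne i$. Hence $w_i(\bL)\le\nu w_i(\bA)+\mu$. Since $\bL^n>0$, we obtain $0.28\,\mu\le\nu\max_iw_i(\bA)$. This proves \eqref{goal}. \qed

\section{Proofs of Theorem \ref{main} and Corollaries \ref{cor1} and \ref{cor2}}

\subsection{Proof of Theorem \ref{main}}
We may take $Q$ to be an integer. Suppose that $N_x(R,Q)=O(R^r)$ and that $Dx$ is not compact. The orbit is bounded, and by Proposition~\ref{short} it has no short periods. Put $Q_1=4Q^2$, and let $M_0\ge1$ be the constant that the definition of this property attaches to $Q_1$.

Fix $l\ge1$. Define $M_l,M_{l-1},\dots,M_1$ in this order, by letting $M_j$ be the constant of Proposition~\ref{core} for $Q_1$ and
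\[
C^{(j)}=(l+1)M_{j+1}\cdots M_l.
\]
Choose an integer $\rho_0\ge\max(M_0,\dots,M_l)$ and put $q_0=0$. Apply Proposition~\ref{core} successively for $j=1,\dots,l$. We obtain scales $\rho_j\in[\rho_{j-1},M_j\rho_{j-1}]$ and points $p_j,q_j$ within $M_j\rho_{j-1}$ of $q_{j-1}$, such that
\begin{equation}\label{absent}
\gamma:p_j\to q'\ [\rho_j,Q_1]\quad\Longrightarrow\quad|q'-q_j|>C^{(j)}\rho_j.
\end{equation}
Put $R=2\rho_l$, and consider the points $a(p_j+v)x$ with $1\le j\le l$ and $|v|\le R/(4M_0)$. Suppose that two of them lie in one Bowen ball of radius $R$. Then $\gamma:p_j+v\to p_{j'}+v'\ [R,Q_1]$ for some $\gamma$, and we may assume $j\le j'$.

If $j<j'$, then $\gamma:p_j\to p_{j'}+v'-v\ [\rho_j,Q_1]$. But
\[
|p_{j'}+v'-v-q_j|\le\rho_l+\sum_{m=j+1}^{j'}M_m\rho_{m-1}\le C^{(j)}\rho_j,
\]
which contradicts \eqref{absent}. So $j=j'$. Since $M_0(|v-v'|+1)\le R$, we get $\gamma=\pm1$, and hence $|v-v'|=O(1)$.

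Each ball therefore contains $O(1)$ of our points. Thus $N_x(R,Q)\ge c\,l\,R^r$, with $c>0$ independent of $l$. For large $l$ this contradicts the hypothesis. \qed

\subsection{Proof of Corollary \ref{cor1}}
The definition, with $y=x$, gives $N_x(R,Q)\le(2CR+1)^r$. \qed

\subsection{Proof of Corollary \ref{cor2}}
Suppose the word of $\phi$ has the same pattern on the cubes of radius $R$ about $p$ and $q$. Then $\sigma=\phi(q+v)\phi(p+v)^{-1}$ is independent of $v$ for $|v|\le R$. For these $v$ the element
\[
a(v)\,(g_q\sigma g_p^{-1})\,a(-v)=g_{q+v}\phi(q+v)\,\big(g_{p+v}\phi(p+v)\big)^{-1}
\]
lies in a fixed compact set. So $\sigma:p\to q\ [R,Q]$ for a fixed $Q$. As $a(\Z^r)$ is cocompact in $D$, we get $N_x(R,Q')\le p_\phi(R)$ for a fixed $Q'$. The first assertion now follows from Theorem~\ref{main}.

Suppose the word comes from a substitution of side $k$ on an alphabet with $A$ letters. Let $n$ be least with $k^n\ge2R+1$. Every pattern of radius $R$ occurs in the $n$-th image of a cube of side $2$. Hence $p_\phi(R)\le A^{2^r}k^{nr}=O(R^r)$. \qed

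\section{A number-theoretic application}

We prove Theorem~\ref{forms}. For $d\in D$ and $z\in\OO^2$, the product of the two coordinates of $d_ig_iz$ is a fixed non-zero multiple of $f_i(z)$. By hypothesis, the non-zero vectors of the lattices $dg\OO^2$ are therefore bounded away from $0$. By Mahler's criterion $D\pi(g)$ is bounded, so it has codings.

Suppose the orbit is compact. Then there is a non-central $\gamma\in\SL(2,\OO)$ with $g\gamma g^{-1}\in D$. The non-zero form $z\mapsto\det(z,\gamma z)$ has coefficients in $K$. Over $K_i$ it vanishes on the two eigenlines of $\gamma$, which are the zero lines of $f_i$. So it is proportional to every $f_i$, contrary to our assumption. Hence the orbit is not compact, and Corollary~\ref{cor2} applies. \qed

\section{Concluding remarks}

Theorem~\ref{main} does not settle the conjecture of \S1. A counterexample with $r\ge3$ must have zero entropy and unbounded $N_x(R,Q)/R^r$, and we have no argument for orbits between these two bounds. The constant $\nu$ in \S6 depends on the dimension of $X$, which is finite only because $\Sigma_k$ has bounded cardinality. For this reason the proof gives no rate of growth for $N_x(R,Q)/R^r$.

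The hypothesis $r\ge3$ is used only in \S6. For $r=2$, the same construction gives two disjoint divisors at infinity. The multiplicative group, with its infinitely many integral points, shows that this alone is no contradiction. So for bounded orbits, as for the locally divergent orbits of \cite{To}, the argument separates rank two from higher rank. Here the distinction is the one between two and three points at infinity in Siegel's theorem.

\end{document}
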